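\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\Pa}{\mathbb{P}_1}
\newcommand{\Pb}{\mathbb{P}_2}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}

\title{The minimax sample size for learning networks of binary variables}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Networks of interacting binary events, such as chromosomal aberrations in tumors, are commonly described by the quadratic exponential (Ising) model. We determine, up to absolute constant factors, how many samples are needed to learn such a network. For $p$ variables, $\ell_1$ width $\lambda$ and failure probability $\delta$, estimating every coupling to within $\eps$ takes $e^{4\lambda}\eps^{-2}\log(p/\delta)$ samples. For maximum degree $d$, no external fields and coupling strengths between $\alpha$ and $\beta$, recovering the graph takes $e^{4\beta(d-1)}\log(p/\delta)/\tanh^2\alpha$ samples, for all $0<\alpha\le\beta$ and $p\ge 4d$. This settles the value of the exponent, which was an open question. The upper bounds are attained in polynomial time and need no acyclicity, incoherence or correlation decay. Earlier polynomial time guarantees grew as $e^{8\lambda}\eps^{-4}$ and $e^{6\beta d}\alpha^{-2}$.
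\end{abstract}

\section{Introduction}

Studies of genomic instability record, for each tumor, whether an aberration is present at each of $p$ loci. Interactions among aberrations are summarized by a graph, in which two loci are joined when they remain dependent given all the others. Loci are many and tumors are few, so it matters how many samples are needed to learn this graph.

Wang, Chao and Hsu (2009) approached the problem through the quadratic exponential model. They derived the model for positive distributions whose graph has no cycles (their Proposition 1) and identified the edges with the non-zero conditional log odds ratios (their Proposition 2). They estimated these ratios by \texttt{LogitNet}, a system of \texttt{lasso} logistic regressions with a symmetric coefficient matrix. Their propositions identify the graph from the population distribution, and give no guarantee for a finite sample.

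Much has since been proved about finite samples. Ravikumar et al.\ (2010) analyzed separate logistic regressions under an incoherence condition, and Bresler (2015) gave a fast algorithm for arbitrary graphs of bounded degree. Suppose that degrees are at most $d$, couplings have size between $\alpha$ and $\beta$, and fields have size at most $h$, and put $\lambda=\beta d+h$. Up to powers of $d$, interaction screening uses $e^{6\lambda}\alpha^{-2}\log p$ samples, and thresholded logistic regression uses $e^{8\lambda}\alpha^{-2}\log p$ (Vuffray et al.\ 2016; Lokhov et al.\ 2018). Exponential growth is unavoidable (Santhanam and Wainwright 2012; see also Shanmugam et al.\ 2014 and Gangrade et al.\ 2020). Lokhov et al.\ (2018) describe the optimal sample size as $e^{c\lambda}$ with $c\in[1,4]$, and note that the value of $c$ is unknown.

Klivans and Meka (2017) replaced the degree bound by a bound $\lambda$ on the $\ell_1$ norm of the parameters at each vertex. In this larger class, Wu et al.\ (2019) estimate all couplings to within $\eps$ from $O\{\lambda^2e^{12\lambda}\eps^{-4}\log(p/\delta)\}$ samples, where $\delta$ is the failure probability. The best bound known to us is $O\{\lambda^2(1+\lambda)^2e^{8\lambda}\eps^{-4}\log(p/\delta)\}$, due to Vuffray et al.\ (2020).

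Here we give upper and lower bounds that match up to absolute constants in both settings. The exponent is $c=4$, the dependence on the accuracy is $\eps^{-2}$, and no power of $d$ or $\lambda$ is needed. The upper bounds come from a new estimator, \texttt{PairBalance}. Like \texttt{LogitNet}, it treats the two ends of an edge symmetrically.

\texttt{PairBalance} is closest to interaction screening, from which it takes the idea of cancelling interactions by exponential weights. It differs in working with the $2\times2$ table of a pair of variables, and in fitting the nuisance parameters without the cell in which both variables are flipped. Several ingredients come from elsewhere. The table is parametrized by its odds ratio as in Chen (2007). The first fit is entropy balancing (Hainmueller 2012), written with the calibration loss of Tan (2020). The second adapts the least squares density ratio criterion of Kanamori et al.\ (2009). Splitting the sample and making nuisance errors enter at second order is the strategy of Chernozhukov et al.\ (2018).

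Section 2 states the main theorem and describes the method. Section 3 constructs the hardest networks. Section 4 deduces the theorem and some consequences, and Section 5 discusses what remains open. The propositions are proved in the appendices.

\section{Methods}

\subsection{Model and Sample Complexity}

We code the variables as $X\in\{-1,1\}^p$ and write the model as
\begin{equation}\label{model}
\Pr(X=x)\propto\exp\Big(\sum_r h_rx_r+\sum_{r<s}J_{rs}x_rx_s\Big),
\end{equation}
with $J_{sr}=J_{rs}$ and $J_{rr}=0$. The log odds ratio $\kappa_{rs}$ of Wang et al.\ equals $4J_{rs}$, and the edge set is $E=\{(r,s):J_{rs}\ne0\}$. The \emph{width} of the model is $\max_r(|h_r|+\sum_t|J_{rt}|)$. We consider three standard classes.
\begin{itemize}
\item $\mathcal W(\lambda)$ contains all models of width at most $\lambda$.
\item $\mathcal W(\lambda,\alpha)$, for $0<\alpha\le\lambda$, contains those that also have $|J_{rs}|\ge\alpha$ on $E$.
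\item $\mathcal D(d,\alpha,\beta,h)$, for $d\ge1$, $0<\alpha\le\beta$ and $h\ge0$, contains all models with degrees at most $d$, with $\alpha\le|J_{rs}|\le\beta$ on $E$, and with $|h_r|\le h$ for all $r$.
\end{itemize}
The \emph{sample complexity} of a task is the least number of independent samples from which some procedure succeeds with probability at least $1-\delta$ under every model in the class. Throughout, $0<\delta\le1/32$ and $L=\log(p/\delta)$.

\begin{theorem}\label{main}
Up to absolute constant factors, the sample complexity is
\begin{enumerate}
\item[(a)] $e^{4\lambda}L/\eps^2$ for achieving $\max_{r,s}|\widehat J_{rs}-J_{rs}|\le\eps$ over $\mathcal W(\lambda)$, when $p\ge4$ and $0<\eps\le\min(1,\lambda/3)$;
\item[(b)] $e^{4(\lambda-\alpha)}L/\tanh^2\alpha$ for recovering $E$ over $\mathcal W(\lambda,\alpha)$, when $p\ge4$;
\item[(c)] $e^{4h+4\beta(d-1)}L/\tanh^2\alpha$ for recovering $E$ over $\mathcal D(d,\alpha,\beta,h)$, when $p\ge4d$.
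\end{enumerate}
The upper bounds hold for all $p\ge2$. They are attained in time polynomial in $p$ and the sample size, with an absolute exponent.
\end{theorem}

The exponents in (b) and (c) have a common meaning. Define the \emph{residual width} as the maximum of $|h_r|+\sum_{t\ne s}|J_{rt}|$ over all edges $(r,s)$, taken in both orders. It bounds the field that an endpoint of an edge receives from sources other than that edge. It is at most $\omega=\lambda-\alpha$ in (b) and at most $\omega=h+\beta(d-1)$ in (c). Both answers are $e^{4\omega}L/\tanh^2\alpha$.

\subsection{Model Fitting}

Fix a pair $(r,s)$ and let $Z$ collect the other variables. For an affine function $g$ of $Z$, let $\|g\|$ be the $\ell_1$ norm of its coefficients, including the intercept. Thus $|g(Z)|\le\|g\|$.

Given reference values $(y_r,y_s)$, label the four values of $(X_r,X_s)$ as cells
\[
0:(y_r,y_s),\qquad 1:(-y_r,y_s),\qquad 2:(y_r,-y_s),\qquad 3:(-y_r,-y_s).
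\]
Let $I_k$ indicate cell $k$, and put $f_k(z)=\log\{\Pr(I_k=1\mid z)/\Pr(I_0=1\mid z)\}$. With $a_r(z)=h_r+\sum_{t\ne r,s}J_{rt}z_t$ and $a_s$ defined likewise, model (\ref{model}) gives
\begin{equation}\label{cells}
\begin{gathered}
f_1=-2y_r(a_r+J_{rs}y_s),\qquad f_2=-2y_s(a_s+J_{rs}y_r),\\
f_3=-2y_ra_r-2y_sa_s=f_1+f_2+\kappa,\qquad \kappa=4y_ry_sJ_{rs}.
\end{gathered}
\end{equation}
If the width is at most $\lambda$, then $\|f_1\|,\|f_2\|\le2\lambda$. Write $\pi=\Pr(I_0=1)$, and let $\mu$ be the law of $Z$ given $I_0=1$, with expectation $\mu[\cdot]$. For every function $g$,
\begin{equation}\label{weights}
\Ex\{I_ke^{-f_k(Z)}g(Z)\}=\Ex\{I_0\,g(Z)\}=\pi\mu[g].
\end{equation}

\texttt{PairBalance} takes as input a width bound $\lambda$, a number $\omega$, and $2n$ samples. Let $\Pa$ and $\Pb$ denote averages over the first and the second $n$ samples, and let $x_+=\max(x,0)$.
\begin{enumerate}
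\item Take $(y_r,y_s)$ to be the most frequent value of $(X_r,X_s)$ in the first half.
\item For $k=1,2$, let $\hat f_k$ minimize $\Pa(I_ke^{-f}+I_0f)$ over affine functions $f$ whose slopes have $\ell_1$ norm at most $2\lambda$. The intercept is free. (If cell $k$ is empty, take $\hat f_k=0$.) Put $\hat f=\hat f_1+\hat f_2$.
\item For real $\theta$, put $W_\theta=\min(e^{-\hat f-\theta},e^{4\omega+3})$ and
\begin{equation}\label{psi}
\Psi(\theta)=\min_{\ell\ \mathrm{affine},\ \|\ell\|\le65}\ \Pb\{I_3W_\theta\,\ell_+^2+I_0(1-2\ell)\}.
\end{equation}
This function is continuous and non-increasing.
\item Let $\hat\kappa$ be the largest $\theta\in[-4\lambda-1,4\lambda+1]$ with $\Psi(\theta)\ge0$, or the left endpoint if there is none. Return $\widehat J_{rs}=y_ry_s\hat\kappa/4$.
\end{enumerate}

We analyze the method under the following condition, in which $C_0$ is a large absolute constant:
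\begin{equation}\label{cond}
\text{width}\le\lambda,\qquad \omega\ge2\lambda/3,\qquad 0<\eps\le1,\qquad n\ge C_0\,e^{4\omega}L/\eps^2 .
\end{equation}
Under (\ref{cond}), the conclusions of the next two propositions hold for all pairs $(r,s)$ on a single event of probability at least $1-\delta$.

Relative to cell 0, cells 1 and 2 have probability at least $e^{-2\lambda}$, while cell 3 may be as rare as $e^{-4\lambda}$. Step 2 avoids cell 3, and so it has samples to spare. The following result, proved in Appendix A, makes this precise.

\begin{proposition}\label{first}
Assume (\ref{cond}). Put $D=f_1+f_2-\hat f$ and $\Lambda=8\lambda+1$. Then $\pi\ge1/5$ and
\[
\|D\|\le2\Lambda,\qquad |\mu[D]|\le\eta,\qquad \mu[\min(D^2,1)]\le\eta,
\]
where $\eta=C\Lambda e^{\lambda}\sqrt{L/n}$ and $C$ is an absolute constant.
\end{proposition}

Both the mean of $D$ and its truncated second moment are of order $n^{-1/2}$. This is the source of the $\eps^{-2}$ rate.

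By (\ref{cells}) and (\ref{weights}), a natural estimate of $e^\kappa$ would be $\Pb(I_3e^{-\hat f})/\Pb I_0$. Apart from the truncation of the weights, this amounts to taking $\ell=1$ in (\ref{psi}). However, it targets $e^\kappa\mu[e^D]$, and rare values of $Z$ with very large $D$ could dominate that mean. The minimization over $\ell$ removes them. For $T=1+\lambda/4$, the function $\ell=1-D/T$ gives zero weight to the samples of cell 3 with $D\ge T$, and Proposition~\ref{first} is strong enough to control those with $D<T$. The norm of this $\ell$ is at most 65 for every $\lambda$, so searching for it costs no power of $\lambda$. Appendix B proves the resulting guarantee.

\begin{proposition}\label{second}
Assume (\ref{cond}). Then $\hat\kappa\le\kappa+\eps$. Moreover, $\hat\kappa\ge\kappa-\eps$ provided that
\begin{equation}\label{notrunc}
\mu(\hat f+\kappa<-4\omega-2)\le10^{-4}\eps .
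\end{equation}
If $f_3\ge-4\omega$ everywhere, the left side of (\ref{notrunc}) is at most $10^{-6}\eps$.
\end{proposition}

The method runs in polynomial time. In Step 2 the intercept can be eliminated in closed form, leaving a Lipschitz convex function on an $\ell_1$ ball. Problem (\ref{psi}) is convex with weights $O(n)$, and Step 4 is a bisection. It suffices to carry out each minimization, and the bisection, to accuracy $1/n$. Indeed, this adds $1/n$ to the bound (\ref{basic}) below, the signs of $\Psi$ in Appendix B hold with margin $\eps/20$, and a further error $1/n$ in $\hat\kappa$ affects none of our uses of Proposition~\ref{second}.

\subsection{Edge Selection}

Suppose now that the residual width is at most $\omega$ and that $|J_{rs}|\ge\alpha$ on $E$. Put $\eps=\tanh\alpha$. For an edge, (\ref{cells}) gives $f_3\ge-4\omega$, so $\hat\kappa$ is accurate. For a non-edge, cell 3 may be too rare to observe, and $\hat\kappa$ may then be far below zero. We therefore check a negative estimate before accepting it.

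\medskip\noindent\textbf{Rule 1.} Select $(r,s)$ if $\hat\kappa\ge2\eps$, or if $\hat\kappa\le-2\eps$ and
\begin{equation}\label{check}
\Pb\big(I_0\one\{\hat f<-4\omega-2\}\big)\le10^{-5}\eps .
\end{equation}

In our classes, $\omega<2\lambda/3$ occurs only when all degrees are at most two. In that case we search over small conditioning sets, following Bresler et al.\ (2013). For a set $S$ not containing $r$ or $s$, put $q_{xy}(u)=\Pr(X_r=x,X_s=y,X_S=u)$ and
\[
\Gamma(S)=\max_u\Big|\sqrt{q_{++}(u)q_{--}(u)}-\sqrt{q_{+-}(u)q_{-+}(u)}\Big|.
\]
Let $\widehat\Gamma(S)$ be the same expression with the empirical frequencies of $n$ samples.

\medskip\noindent\textbf{Rule 2.} Select $(r,s)$ if every set of at most two other vertices is contained in a set $S$ of at most four other vertices with $\widehat\Gamma(S)\ge\eps e^{-2\omega}/128$.

\begin{proposition}\label{select}
Suppose that the width is at most $\lambda$, the residual width is at most $\omega$, $|J_{rs}|\ge\alpha$ on $E$, and $n\ge C_0e^{4\omega}L/\tanh^2\alpha$. If $\omega\ge2\lambda/3$, Rule 1 returns $E$ with probability at least $1-\delta$. If all degrees are at most two, the same is true of Rule 2.
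\end{proposition}

The proof is in Appendix C.

\section{Least Favorable Networks}

The lower bounds rest on the identity
\begin{equation}\label{swap}
(x_1x_2+x_3x_4)-(x_1x_4+x_3x_2)=(x_1-x_3)(x_2-x_4).
\end{equation}
It shows that the matchings $\{12,34\}$ and $\{14,32\}$ can be told apart only from samples with both $x_1\ne x_3$ and $x_2\ne x_4$. A field of strength $\omega$ makes each disagreement as rare as $e^{-2\omega}$, and the two together as rare as $e^{-4\omega}$.

Fix $d\ge1$, $\alpha>0$, $\beta\ge0$, $h\ge0$ and $p\ge4d$, and put $N=2\max(1,\lfloor d/2\rfloor)$. The networks are built as follows.
\begin{enumerate}
\item A \emph{half-block} has $d-1$ core vertices with field 0 and $N$ outer vertices with field $h$. Every core vertex is joined to every outer vertex with coupling $\beta$.
\item A \emph{block} consists of two half-blocks, and so has at most $4d$ vertices. Divide its outer vertices into $N/2$ quadruples. In each quadruple, vertices $1,3$ come from the first half-block and vertices $2,4$ from the second.
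\item Take $\lfloor p/(4d)\rfloor$ disjoint blocks. The remaining vertices are isolated and have field 0.
\item In each quadruple, add either the matching $\{12,34\}$ or the matching $\{14,32\}$, with coupling $\alpha$.
\end{enumerate}
With $m$ quadruples in all, this gives $2^m$ models with distinct edge sets. All degrees are at most $d$. Appendix D proves the following bound.

\begin{proposition}\label{lower}
Let $\omega=h+\beta(d-1)$. If a procedure recovers $E$ from $n$ samples with probability at least $1-\delta$ under each of these models, then
\[
n\ge\frac{e^{4\omega}L}{10240\,\tanh^2\alpha}.
\]
\end{proposition}

\section{Application to the Model Classes}

\subsection{Proof of Theorem \ref{main}}

For the upper bound in (a), take $\omega=\lambda$. Every pair then has $f_3\ge-4\omega$, and Proposition~\ref{second} gives $|\widehat J_{rs}-J_{rs}|\le\eps/4$.

For (b), take $\omega=\lambda-\alpha$. If $\alpha\le\lambda/3$, then $\omega\ge2\lambda/3$. Otherwise no vertex can have three edges. For (c), take $\lambda=h+\beta d$ and $\omega=h+\beta(d-1)$. Then $\omega\ge2\lambda/3$ unless $d\le2$. Proposition~\ref{select} therefore gives the upper bound in every case.

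The lower bound in (c) is Proposition~\ref{lower}. For (b), apply that proposition with $d=1$ and $h=\lambda-\alpha$, which gives models in $\mathcal W(\lambda,\alpha)$. For (a), use the same models with $\alpha=3\eps$. An estimate with error at most $\eps$ then determines $E$, and $e^{4(\lambda-3\eps)}/\tanh^2(3\eps)\ge e^{4\lambda-12}/(9\eps^2)$. \hfill$\square$

\subsection{Acyclic Networks and Networks without Fields}

The models just used for (a) and (b) are matchings. Both statements therefore remain true when the graph is known to have no cycles, as Wang et al.\ (2009) assume. That assumption reduces the worst case sample size by at most a constant factor.

External fields are not essential either. With $d=3$, $h=0$ and $\beta=(\lambda-\alpha)/2$, the models of Section 3 have width $\lambda$ and $\omega=\lambda-\alpha$. Hence, for $p\ge12$, part (a) holds for models without fields, and so does part (b) when $\alpha\le\lambda/3$.

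These bounds conflict with one statement in the literature. Theorem 3(a) in the arXiv version of Santhanam and Wainwright (2012) asserts that, when the edge weights of each candidate graph are known, a sample size of order $e^{2\lambda}dL/\sinh^2(\alpha/2)$ suffices at width $\lambda$. Four vertices show that this fails for large $\lambda$. Take $J_{13}=J_{24}=\beta$ and no fields, and add either matching in (\ref{swap}) with coupling $\alpha$, so that $\lambda=\beta+\alpha$. By symmetry the two models have the same normalizing constant, which is at least $2e^{2\beta+2\alpha}$. They differ only on four configurations, each of weight at most $e^{-2\beta+2\alpha}$. Their total variation distance is thus at most $2e^{-4\beta}$, and for fixed $\alpha$ they cannot be distinguished from $O(e^{2\beta})$ samples. Our proofs use no result of that paper.

\section{Final Remarks}

The cost of learning a binary network is set by how often the two ends of an edge leave their preferred states together. The other parameters can be fitted from the more frequent single departures, and not knowing them costs only a constant factor.

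Several questions remain. Our procedures take the class parameters as input, and we have not tried to make the constants small enough for practical use. \texttt{PairBalance} solves convex programs for every pair, so it is slower than nodewise regression. We do not know whether \texttt{LogitNet} or interaction screening attains the optimal sample size without modification. Finally, the lower bound in part (c) leaves out the range $d<p<4d$.

\section*{Appendix A: Proof of Proposition \ref{first}}

\paragraph{Conventions.}
Put $\xi=\sqrt{L/n}$ and $c_0=C_0^{-1/2}$, so that $\xi\le c_0\eps e^{-2\omega}$. The letter $C$ denotes absolute constants that do not depend on $c_0$, and $c_0$ is chosen small at the end. Let $U_t$ range over the constant 1 and the coordinates of $Z$, and let $\psi(x)=\min(x^2,1)$.

We use two concentration bounds, each of which fails with probability at most $2e^{-10L}$. The first is Bernstein's inequality. If $|Y|\le K$ and $\Ex|Y|\le v$, then for $j=1$ or $2$,
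\begin{equation}\label{bern}
|(\mathbb P_j-\Ex)Y|\le C(\sqrt{vK}\,\xi+K\xi^2).
\end{equation}
The second is that, if $0\le V\le K$ and $\Ex V\le1$, then
\begin{equation}\label{unif}
F:=\sup_{\|g\|\le\Lambda}|(\Pa-\Ex)\{V\psi(g)\}|\le C(\Lambda\sqrt K\,\xi+K\xi^2).
\end{equation}

To prove (\ref{unif}), let $\sigma_i$ be independent random signs. The contraction principle (Ledoux and Talagrand 1991, Theorem 4.12) states that $\Ex\sup_x|\sum_i\sigma_i\varphi_i(x_i)|\le2\Ex\sup_x|\sum_i\sigma_ix_i|$ when $x$ ranges over a bounded set and the $\varphi_i$ are 1-Lipschitz with $\varphi_i(0)=0$. Apply it with $x_i=V_ig(Z_i)$ and $\varphi_i(x)=V_i\psi(x/V_i)/2$, taking $\varphi_i=0$ if $V_i=0$. Together with symmetrization, the sub-Gaussian maximal inequality and $\Ex V^2\le K$, this gives
\[
\Ex F\le8\Lambda\,\Ex\max_t\Big|\frac1n\sum_i\sigma_iV_iU_{it}\Big|\le8\Lambda\sqrt{2K\log(2p)/n}.
\]
For functions with values in $[0,K]$ and variances at most $K$, the inequality of Bousquet (2002) gives $F\le2\Ex F+\sqrt{2Ku/n}+2Ku/n$ with probability at least $1-e^{-u}$. Taking $u=10L$ proves (\ref{unif}).

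On the first half of the sample we apply these bounds for all four possible reference cells, so they hold for the one selected. On the second half we apply them conditionally on the first. The analysis of \texttt{PairBalance} and Rule 1 uses at most $30p$ such bounds per pair. All of them hold except with probability at most $30p^3e^{-10L}\le\delta$, and we work on this event.

\paragraph{Proof.}
Since $\Pa I_0\ge1/4$, inequality (\ref{bern}) gives $\pi\ge1/5$. Fix $k\in\{1,2\}$ and put
\[
V=I_ke^{-f_k},\qquad \Delta=\hat f_k-f_k,\qquad \zeta=e^\lambda\xi .
\]
Then $0\le V\le e^{2\lambda}$, and (\ref{cond}) gives $\zeta\le c_0\eps e^{-\lambda/3}$. By (\ref{weights}) and (\ref{bern}), for every $t$,
\begin{equation}\label{grad}
|\Pa(VU_t)-\pi\mu[U_t]|\le C\zeta,\qquad |\Pa(I_0U_t)-\pi\mu[U_t]|\le C\zeta .
\end{equation}
In particular, $\Pa V/\Pa I_0\in[1/2,2]$. So cell $k$ is not empty and the minimizer in Step 2 exists. Optimality in the intercept gives
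\begin{equation}\label{intercept}
\Pa(Ve^{-\Delta})=\Pa I_0 .
\end{equation}
The slopes of $\Delta$ have $\ell_1$ norm at most $4\lambda$. By (\ref{intercept}), its intercept is then at most $4\lambda+\log2$ in absolute value. Hence $\|\Delta\|\le\Lambda$.

The true $f_k$ is feasible in Step 2, so $\Pa\{V(e^{-\Delta}-1)+I_0\Delta\}\le0$. Put $\phi(x)=e^{-x}-1+x$, and note that $\phi\ge\psi/3$. Using (\ref{grad}), we obtain
\begin{equation}\label{basic}
0\le\Pa\{V\phi(\Delta)\}\le\Pa\{(V-I_0)\Delta\}\le C\Lambda\zeta .
\end{equation}
By (\ref{intercept}),
\[
\Pa(V\Delta)=\Pa\{V\phi(\Delta)\}+\Pa(V-I_0).
\]
The right side is at most $C\Lambda\zeta$ in absolute value. By (\ref{grad}), the left side is within $C\Lambda\zeta$ of $\pi\mu[\Delta]$. Therefore $|\mu[\Delta]|\le C\Lambda\zeta$. Next, (\ref{weights}), (\ref{unif}) and (\ref{basic}) give
\[
\pi\mu[\psi(\Delta)]\le3\Pa\{V\phi(\Delta)\}+C\Lambda\zeta\le C\Lambda\zeta .
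\]
Finally, $-D$ is the sum of the two functions $\Delta$, and $\psi(x+y)\le2\psi(x)+2\psi(y)$. \hfill$\square$

\section*{Appendix B: Proof of Proposition \ref{second}}

Condition on the first half, so that $\hat f$ and $D$ are fixed functions. Put $T=1+\lambda/4$ and $B=e^{4\omega+3}$. We have
\begin{equation}\label{slack}
\Lambda\le32T,\qquad \sqrt B\,\xi\le Cc_0\eps,\qquad e^T\eta\le Cc_0\eps\Lambda e^{-\lambda/12}\le Cc_0\eps .
\end{equation}
Also $\pi(1-e^{-\eps})\ge\eps/10$.

We need two elementary inequalities, valid for $|x|\le2\Lambda$:
\begin{align*}
e^x(1-x/T)_+^2&\le1+(1-2/T)x+Ce^T\psi(x),\\
e^{-x}\one\{|x|\le1\}&\le1-x+Ce^T\psi(x).
\end{align*}
For $|x|\le1$ they follow from Taylor's theorem, since $T\ge1$. For $|x|>1$ we have $\psi(x)=1$, both left sides are at most $e^T$, and the linear terms are at most $2\Lambda\le64e^T$ in absolute value. Substituting $x=D$ and using Proposition~\ref{first} and (\ref{slack}) gives
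\begin{equation}\label{moments}
\mu[e^D(1-D/T)_+^2]\le1+Cc_0\eps,\qquad \mu[e^{-D}\one\{|D|\le1\}]\le1+Cc_0\eps .
\end{equation}

\paragraph{Upper bound on $\hat\kappa$.}
Take $\theta=\kappa+\eps$ and $\ell=1-D/T$. This $\ell$ is feasible, since $\|\ell\|\le1+2\Lambda/T\le65$. Because $f_3=\hat f+D+\kappa$, we have $W_\theta e^{f_3}\le e^{D-\eps}$. By (\ref{weights}) and (\ref{moments}),
\[
\Ex(I_3W_\theta\ell_+^2)\le\pi e^{-\eps}(1+Cc_0\eps),\qquad
\Ex\{I_0(1-2\ell)\}=\pi(-1+2\mu[D]/T)\le-\pi+2\eta .
\]
The first variable lies in $[0,65^2B]$ and has mean at most 2. The second is at most 131 in absolute value. By (\ref{bern}) and (\ref{slack}), each average is within $Cc_0\eps$ of its mean. Thus
\[
\Psi(\kappa+\eps)\le-\eps/10+Cc_0\eps\le-\eps/20 .
\]
Since $\Psi$ is non-increasing and $|\kappa|\le4\lambda$, it follows that $\hat\kappa\le\kappa+\eps$.

\paragraph{Lower bound on $\hat\kappa$.}
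Assume (\ref{notrunc}) and take $\theta=\kappa-\eps$. Define
\[
A=\{z:|D|\le1,\ \hat f+\kappa\ge-4\omega-2\},\qquad w=\one_Ae^{-D-\eps},\qquad R=I_3W_\theta w .
\]
Then $\mu(A^c)\le\eta+10^{-4}\eps$. On $A$ the weight $W_\theta$ is not truncated, so $R=I_3\one_Ae^{-f_3}$. By (\ref{weights}), $\Ex(Rg)=\pi\mu[\one_Ag]$ for every $g$. Also $0\le w\le e$ and $0\le R\le eB$.

Since $w\ge0$, we have $\ell_+^2\ge2w\ell-w^2$ for every $\ell$. The objective in (\ref{psi}) is therefore at least
\begin{equation}\label{dual}
2\,\Pb\{(R-I_0)\ell\}+\Pb(I_0-Rw).
\end{equation}
By (\ref{bern}), $|\Pb\{(R-I_0)U_t\}|\le\mu(A^c)+Cc_0\eps$ for every $t$. So for all feasible $\ell$, the first term of (\ref{dual}) is at least
\[
-130\{\mu(A^c)+Cc_0\eps\}\ge-0.013\,\eps-Cc_0\eps .
\]
By (\ref{bern}) and (\ref{moments}), the second term is at least
\[
\pi\big(1-e^{-\eps}\mu[\one_Ae^{-D}]\big)-Cc_0\eps\ge\eps/10-Cc_0\eps .
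\]
Hence $\Psi(\kappa-\eps)\ge\eps/20$. The point $\kappa-\eps$ lies in the interval of Step 4, so $\hat\kappa\ge\kappa-\eps$.

For the last assertion, note that $\hat f+\kappa=f_3-D$. If $f_3\ge-4\omega$, the event in (\ref{notrunc}) implies $D>2$. Its probability is then at most $\eta\le10^{-6}\eps$. \hfill$\square$

\section*{Appendix C: Proof of Proposition \ref{select}}

\paragraph{Rule 1.}
Condition (\ref{cond}) holds with $\eps=\tanh\alpha$. Put $\nu=\mu(\hat f<-4\omega-2)$. By (\ref{bern}), the left side of (\ref{check}) is within $10^{-6}\eps$ of $\pi\nu$.

Suppose that $(r,s)\notin E$, so that $\kappa=0$. Proposition~\ref{second} gives $\hat\kappa\le\eps$. If (\ref{check}) holds, then $\nu\le5(10^{-5}+10^{-6})\eps$, which implies (\ref{notrunc}) and hence $\hat\kappa\ge-\eps$. So the pair is not selected.

Suppose that $(r,s)\in E$. Then $|\kappa|\ge4\alpha\ge4\eps$ and $f_3\ge-4\omega$, so $|\hat\kappa-\kappa|\le\eps$. If $\kappa>0$, the pair is selected. If $\kappa<0$, then $\hat\kappa\le-3\eps$ and $\nu\le\mu(\hat f+\kappa<-4\omega-2)\le10^{-6}\eps$. So (\ref{check}) holds and the pair is again selected.

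\paragraph{Rule 2.}
The rule uses the frequencies of at most $(2p)^6$ events. With probability at least $1-2(2p)^6e^{-10L}\ge1-\delta$, inequality (\ref{bern}) gives $|\hat q-q|\le C(\sqrt q\,\xi+\xi^2)$ for all of them. Treating $q\ge\xi^2$ and $q<\xi^2$ separately, we get $|\sqrt{\hat q}-\sqrt q|\le C\xi$. Therefore, for all pairs and all $|S|\le4$,
\[
|\widehat\Gamma(S)-\Gamma(S)|\le C\xi<\eps e^{-2\omega}/128 .
\]

If $(r,s)\notin E$, consider the set of neighbors of $r$, which has at most two elements. For every $S$ containing it, $X_r$ and $X_s$ are independent given $X_S$. So $\Gamma(S)=0$ and the pair is not selected.

If $(r,s)\in E$, take any set of at most two other vertices and add the remaining neighbors of $r$ and $s$. The resulting set $S$ has at most four elements, so some $u$ has $\Pr(X_S=u)\ge1/16$. Given $X_S=u$, the pair has law $\exp(J_{rs}xy+a_rx+a_sy)/M$ with constants $|a_r|,|a_s|\le\omega$. Thus $M\le4e^{|J_{rs}|+2\omega}$, and
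\[
\Gamma(S)\ge\frac{2\sinh|J_{rs}|}{16M}\ge\frac{1-e^{-2\alpha}}{64}\,e^{-2\omega}\ge\frac{\eps e^{-2\omega}}{64}.
\]
So the pair is selected. \hfill$\square$

\section*{Appendix D: Proof of Proposition \ref{lower}}

Choose the $m$ matchings independently and uniformly at random. We bound the average error probability from below.

\paragraph{One sample.}
Condition on the core variables of a block. The outer vertices of its two half-blocks then receive fields $H$ and $H'$, each equal to $h$ plus $\beta$ times the sum of the corresponding core variables. Every matched pair has the normalizing constant
\[
M=2e^\alpha\cosh(H+H')+2e^{-\alpha}\cosh(H-H')\ge4\cosh\alpha .
\]
There are $N$ matched pairs, so the law of the core is proportional to $M^N$. It does not depend on the matchings. Given the core, the quadruples are independent.

Let $Q$ and $Q'$ be the conditional laws of a quadruple under its two matchings. By (\ref{swap}), they differ only at the four points with $x_3=-x_1$ and $x_4=-x_2$. At each of these, one law has mass $e^{2\alpha}/M^2$ and the other has mass $e^{-2\alpha}/M^2$. Hence
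\[
\gamma:=1-\sum\sqrt{QQ'}=\frac12\sum(\sqrt Q-\sqrt{Q'})^2=\frac{8\sinh^2\alpha}{M^2}\le\frac12 .
\]
The core has $4^{d-1}$ configurations, and $M\ge e^{\alpha+2\omega}$ when all its variables equal 1. Therefore
\[
\Ex M^{-N}=\frac{4^{d-1}}{\sum_{\rm core}M^N}\le4^{d-1}e^{-N(\alpha+2\omega)} .
\]
Since $N\ge\max(2,d-1)$, Jensen's inequality gives $\Ex M^{-2}\le(\Ex M^{-N})^{2/N}\le16e^{-2\alpha-4\omega}$. As $e^{-\alpha}\sinh\alpha\le\tanh\alpha$, we conclude that
\[
\Ex\gamma\le\rho:=128\,e^{-4\omega}\tanh^2\alpha .
\]

\paragraph{All samples.}
Condition on the core variables and the isolated variables in all $n$ samples. Their law does not depend on the matchings, so what remains is $m$ independent tests between two equally likely hypotheses. Let $\gamma_{ij}$ be the value of $\gamma$ for sample $i$ and quadruple $j$, and put $Y_j=\sum_i\gamma_{ij}$.

For any two distributions $P$ and $P'$, the Cauchy--Schwarz inequality gives $\sum\min(P,P')\ge\frac12(\sum\sqrt{PP'})^2$. The Bayes error $b_j$ of the $j$th test therefore satisfies
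\[
b_j\ge\frac14\prod_i(1-\gamma_{ij})^2\ge\frac14e^{-4Y_j},
\]
where we used $1-\gamma\ge e^{-2\gamma}$ for $0\le\gamma\le1/2$.

Let $\bar Y$ be the average of the $Y_j$. By independence and convexity, any procedure finds all the matchings with conditional probability at most
\[
\prod_j(1-b_j)\le\exp\Big(-\frac14\sum_je^{-4Y_j}\Big)\le\exp\Big(-\frac m4e^{-4\bar Y}\Big).
\]
By Markov's inequality, $\bar Y\le2n\rho$ with probability at least $1/2$. Hence
\[
\delta\ge\frac12\Big\{1-\exp\Big(-\frac m4e^{-8n\rho}\Big)\Big\}.
\]
Since $-\log(1-2\delta)\le4\delta$, this gives $8n\rho\ge\log x$, where $x=m/(16\delta)\ge2$.

Finally, $m=(N/2)\lfloor p/(4d)\rfloor\ge(d/3)\cdot p/(8d)=p/24$. So $p/\delta\le384x\le x^{10}$, and $n\ge L/(80\rho)$, as claimed. \hfill$\square$

\end{document}
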